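\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\id}{id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fC}{\mathfrak{C}}

\title{First order rigidity of uniform lattices in Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

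\begin{document}

\begin{abstract}
Let $\Gamma$ be a group acting properly and cocompactly on a thick irreducible Euclidean building of dimension at least two, or a lattice of Burger--Mozes type in a product of trees. We show that a single first order sentence distinguishes $\Gamma$ from all other finitely generated groups. If the action is faithful, then $\Gamma$ is bi-interpretable with the ring $\Z$. These groups need not be arithmetic, linear or residually finite, and some of them are simple.
\end{abstract}

\maketitle

\section{Introduction}

Avni, Lubotzky and Meiri \cite{ALM} proved that a non-uniform higher-rank arithmetic group of characteristic zero is determined, among finitely generated groups, by its first order theory. We show that higher-rank geometry forces this rigidity even when no arithmetic structure is present: it holds, in a stronger form, for all uniform lattices in irreducible Euclidean buildings of dimension at least two.

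We first describe the groups. Our Euclidean buildings are thick and locally finite. An irreducible one of dimension at least three is the Bruhat--Tits building of a simple algebraic group over a local field. In dimension two there are also \emph{exotic} buildings, which come from no algebraic group. Uniform lattices in exotic buildings of type $\widetilde A_2$ are not linear \cite{BCL}, and in type $\widetilde C_2$ there are lattices which are simple groups \cite{TW,LW}. The other well-known non-linear lattices are the simple groups of Burger and Mozes \cite{BM2}, which act on products of two trees. The next definition covers both families.

\begin{definition}\label{def:lattice}
A \emph{higher-rank building lattice} is a group $\Gamma$ acting faithfully, properly and cocompactly by automorphisms on a building $X$, in one of the following two situations.
\begin{enumerate}
\item[(I)] $X$ is an irreducible Euclidean building of dimension $r\ge2$.
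\item[(T)] $X=T_1\times\cdots\times T_r$ is a product of $r\geq 2$ trees and $\Gamma\le\prod_j\Aut(T_j)$. For each $i$, the closure of the image of $\Gamma$ in $\prod_{j\ne i}\Aut(T_j)$ contains a product $\prod_{j\neq i}G_j$ of closed subgroups $G_j\le \Aut(T_j)$ that are $2$-transitive on $\partial T_j$.
\end{enumerate}
\end{definition}

No transitivity is assumed in (I). For two trees, the condition in (T) is the boundary transitivity under which Burger and Mozes work.

Some of the rigidity of arithmetic groups is known to survive in this setting. For example, the Normal Subgroup Theorem was proved for Burger--Mozes lattices in \cite{BM2} and for exotic lattices in \cite{LW}. We are concerned with the following property.

\begin{definition}
A finitely generated group $\Phi$ is \emph{first order rigid} if, up to isomorphism, no other finitely generated group satisfies the same first order sentences. It is \emph{quasi-finitely axiomatizable} if there is one sentence whose only finitely generated model, up to isomorphism, is $\Phi$.
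\end{definition}

\begin{theorem}\label{thm:main}
Let $\Phi$ be a group with a finite normal subgroup $N$ such that $\Phi/N$ is a higher-rank building lattice. Then $\Phi$ is quasi-finitely axiomatizable. In particular, every group that acts properly and cocompactly on an irreducible Euclidean building of dimension at least two is first order rigid.
\end{theorem}

We deduce this from a description of all the definable sets. The notion of bi-interpretability is recalled in \S\ref{sec:prelim}.

\begin{theorem}\label{thm:biint}
Every higher-rank building lattice is bi-interpretable with the ring $\Z$.
\end{theorem}

Since arithmetic is hereditarily undecidable and defines every recursively enumerable set, we get the following.

\begin{corollary}\label{cor:def}
The first order theory of a higher-rank building lattice is undecidable, and all its finitely generated subgroups are definable.
\end{corollary}

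\begin{remark}
The closest earlier work is that of Avni and Meiri \cite{AM}. They proved bi-interpretability with $\Z$ for centerless higher-rank arithmetic groups of characteristic zero that are either non-uniform, or uniform of orthogonal type in at least nine variables. They conjectured it for all irreducible higher-rank lattices in semisimple groups. Chevalley groups were treated in \cite{ST}. These proofs, like the one in \cite{ALM}, rely on unipotent elements or on congruence subgroups, and so do not apply to simple lattices. Finitely presented simple groups of a different kind can be bi-interpretable with $\Z$: Lasserre \cite{Las} proved this for Thompson's group $T$.

Our argument does not distinguish between exotic and algebraic buildings. It therefore also applies, modulo the center, to every uniform lattice in a simple group of rank at least two over a non-archimedean local field of any characteristic.
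\end{remark}

\begin{remark}
Higher rank and some form of irreducibility are both needed. A torsion-free uniform lattice in a single tree is free, and is not first order rigid \cite{Sel}. The diagonal subgroup of $F_2\times F_2$ is not definable, because a definable subset of a direct product is a finite union of rectangles.
\end{remark}

\begin{remark}
We do not settle the conjecture of \cite{AM} in full, since we do not treat lattices in Lie groups. Our proof starts from elements with virtually cyclic centralizers, and a uniform lattice in $\SL_3(\mathbb{C})$ has none. We also do not know which irreducible lattices in products of trees remain rigid when the transitivity in (T) is dropped.
\end{remark}

Here is the idea of the proof. Consider the elements of $\Gamma$ that translate along a straight line of edges through a fixed base point, with the two edges at that point prescribed. They form a semigroup $P$ which is almost free. Each such element also rotates the building around its line, and we call this rotation its holonomy. If the holonomy has no fixed direction, then the centralizer of the element is virtually cyclic, which is a first order condition. We construct finitely many words which take straight elements to elements of this kind, and which take any other element to one whose centralizer contains $\Z^2$. This makes $P$ definable, and in a definable free monoid one can code finite sets.

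Several ingredients come from elsewhere. Reading geometry from the ranks of centralizers goes back to Prasad and Raghunathan \cite{PR}. The link between singular geodesics and groups of projectivities is central in \cite{BCL}, and we use a finite version of it. The coding in free monoids is Quine's \cite{Qui}, and the passage from finite sets to bi-interpretability follows the point of view of \cite{KMS}.

Section \ref{sec:prelim} collects the background. Section \ref{sec:criterion} gives a criterion for bi-interpretability with $\Z$. In Section \ref{sec:holonomy} we study the holonomy, and in Section \ref{sec:definable}, which is the heart of the paper, we prove that $P$ is definable. The theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Definable always means definable with parameters, and a \emph{word} may have coefficients in $\Gamma$. A group $\Gamma$ is \emph{bi-interpretable} with $\Z$ if each of the two structures can be interpreted in the other so that the two resulting isomorphisms are definable. These are the isomorphism between $\Gamma$ and its copy inside $\Gamma$, and the one between $\Z$ and its copy inside $\Z$. One may replace $\Z$ by the semiring $\N$.

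Khelif showed that a finitely generated group bi-interpretable with $\Z$ is quasi-finitely axiomatizable and prime. In a prime group the $\Aut(\Gamma)$-orbit of a generating tuple is definable without parameters. Together these give:

\begin{theorem}[\cite{Khe,Nie,OS}]\label{thm:Khelif}
Let $\Gamma$ be bi-interpretable with $\Z$ and generated by a finite tuple $\vec g$. There is a formula $\psi(\vec x)$ without parameters such that, for every finitely generated group $\Delta$ and tuple $\vec h$ in $\Delta$, the statement $\psi(\vec h)$ holds if and only if $\vec g\mapsto\vec h$ extends to an isomorphism $\Gamma\to\Delta$.
\end{theorem}

Outside \S\ref{sec:criterion}, $\Gamma$ and $X$ are as in Definition \ref{def:lattice}. We write $\Gamma_0$ for the finite index normal subgroup of $\Gamma$ that preserves the types of vertices. The space $X$ is CAT(0). Hence $\Gamma$ is finitely presented, its finite subgroups have bounded order, and its abelian subgroups are finitely generated \cite[III.$\Gamma$.1.1]{BH}.

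We use the complete system of apartments, and refer to \cite{AB,KL,Par} for the basic theory. Let $W$ be the finite Weyl group, let $\fC\subset\R^r$ be a closed Weyl chamber, and let $\lambda_1,\dots,\lambda_r$ be the unit vectors on its extreme rays. Two points $p,q\in X$ lie in an apartment, and the vector $q-p$ has a unique $W$-translate $\sigma(p,q)\in\fC$. The function $\sigma$ is $\Gamma_0$-invariant and $1$-Lipschitz in each variable. The link $\Lk(v)$ of a vertex $v$ is a finite thick spherical building. If $v$ is special, its Weyl group is $W$. We need three standard facts.

\begin{enumerate}
\item[(B1)] In a thick spherical building, two vertices of the same type have a common opposite \cite[3.30]{Tit}.

\item[(B2)] In a finite thick spherical building, two opposite vertices have the same number of opposites. Indeed, all chambers have the same number of opposite chambers. For a vertex $v$, this number is the number of opposites of $v$ times the corresponding number for the residue of $v$, and opposite vertices have isomorphic residues.

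\item[(B3)] If a geodesic line $\ell\subset X$ contains an extreme ray of a sector $Q$, then $\ell\cup Q$ lies in an apartment. Indeed, an apartment through $\ell$ contains a sector with the same tip as $Q$, which contains the other half of $\ell$ and whose germ is opposite to that of $Q$. Two sectors with opposite germs lie in an apartment \cite[\S1]{Par}.
\end{enumerate}

In case (T) we also use the following \cite[Lemma 3.1.1 and Proposition 3.1.2]{BM1}. Suppose that a closed group $G\le\Aut(T)$ is $2$-transitive on $\partial T$. Then it is transitive on unoriented edges, and each vertex stabilizer is transitive on $\partial T$ and $2$-transitive on the neighbors of the vertex. Moreover, every closed subgroup of finite index in $G$ is again $2$-transitive on $\partial T$. In particular, $\Gamma_0$ also satisfies (T).

Every definable set in this paper is built from the set in the next lemma.

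\begin{lemma}\label{lem:U}
There is a definable set $U\subset\Gamma$ with the following properties. Let $\gamma\in\Gamma_0$ be a hyperbolic element and let $p$ be a point on one of its axes.
\begin{enumerate}
\item If $\gamma$ has only one axis, then $\gamma\in U$.
\item If $\sigma(p,\gamma p)$ is not on an extreme ray of $\fC$, then $\gamma\notin U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ bound the orders of the finite subgroups of $\Gamma$, and let $m=b!$. Define $U$ to be the set of $\gamma$ for which
\[
A_\gamma=\{c^{m^2}\mid c\in C_\Gamma(\gamma)\}
\]
is an abelian subgroup in which the squares have index at most $2$.

If $\gamma$ has only one axis, then $C_\Gamma(\gamma)$ acts on it properly by translations. So $C_\Gamma(\gamma)=F\rtimes\langle t\rangle$ with $F$ finite. The element $t^m$ centralizes $F$. For $c\in Ft^i$ we have $c^m\in Ft^{im}$, and therefore $c^{m^2}=t^{im^2}$. Thus $A_\gamma=\langle t^{m^2}\rangle$ and $\gamma\in U$.

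In the second case, the attracting point of $\gamma$ is not a vertex of the building at infinity. Since $\gamma$ preserves types, it fixes a vertex $\xi$ of the smallest simplex containing that point. The displacement function of $\gamma$ is convex and bounded on the ray $[p,\xi)$, so this ray lies in $\Min(\gamma)$. It is not parallel to the axis, so $\Min(\gamma)=\R\times Y$ with $Y$ unbounded. The centralizer acts cocompactly on $\Min(\gamma)$ \cite{Rua}, so $C_\Gamma(\gamma)/\langle\gamma\rangle$ is an infinite group acting properly and cocompactly on the CAT(0) space $Y$. Such a group has an element of infinite order \cite{Swe}. Hence $C_\Gamma(\gamma)$ contains $\Z^2$. If $A_\gamma$ is an abelian group, then it is finitely generated of rank at least two, and its squares have index at least $4$.
\end{proof}

\section{Definable free monoids lead to bi-interpretability}\label{sec:criterion}

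In this section $\Gamma$ is an arbitrary group. We borrow the word ``rich'' from \cite{KMS}.

\begin{definition}
A set $A\subset\Gamma$ is \emph{rich} if for every $k$ there is a formula $\phi(x_1,\dots,x_k,\vec y)$ such that all the sets $\{\vec x\in\Gamma^k\mid\phi(\vec x,\vec b)\}$ are finite, and every finite subset of $A^k$ is one of them.
\end{definition}

\begin{lemma}\label{lem:words}
If $A$ is rich and $w_1,\dots,w_s$ are words in $m$ variables, then every subset of $\bigcup_iw_i(A^m)$ is rich.
\end{lemma}

\begin{proof}
A finite set of $k$-tuples from $\bigcup_iw_i(A^m)$ is a union of $s^k$ sets, each the image of a finite subset of $A^{mk}$ under one of the maps $w_{i_1}\times\dots\times w_{i_k}$.
\end{proof}

\begin{lemma}\label{lem:Quine}
Let $M\subset\Gamma$ be a definable submonoid which is free on an alphabet, possibly infinite, with at least two letters. Then $M$ is rich.
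\end{lemma}

\begin{proof}
Let $a\neq b$ be letters. For $x,w\in M$, call $x$ a factor of $w$ if $w\in MxM$. Given $z$, put $m_i=ba^izb$ and
\[
B(\vec x)=m_0x_1m_1x_2\cdots x_km_k.
\]
Let $\phi(\vec x,w,z)$ say that $w$, $z$ and the $x_i$ lie in $M$, that $z$ is a factor of no $x_i$, and that $B(\vec x)$ is a factor of $w$. The sets so defined are finite, since $w$ has finitely many factors.

Given a finite $R\subset M^k$, take $z=a^n$ with $n\geq1$ larger than the length of every entry of $R$. Let $w$ be the product of the blocks $B(\vec x)$, $\vec x\in R$. The maximal runs of $a$ in $w$ of length at least $n$ are exactly those in the markers $m_i$. If $\phi(\vec x,w,z)$ holds, then the markers of $B(\vec x)$ must be consecutive markers of $w$, and their lengths show that they are those of one block. Hence $\phi(\vec x,w,z)$ defines $R$.
\end{proof}

\begin{theorem}\label{thm:criterion}
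Let $\Gamma$ be a finitely presented group, with finitely generated subgroups $\Lambda$ and $H$. Assume that:
\begin{enumerate}
\item $\Lambda$ is rich and contains an element $t$ of infinite order.
\item $H$ is definable and $\Gamma$ acts faithfully on $\Gamma/H$.
\item $\Gamma=\Lambda FH$ for a finite set $F$.
\end{enumerate}
Then $\Gamma$ is bi-interpretable with $\Z$.
\end{theorem}

\begin{proof}
By (1) we can quantify over a family of finite subsets $R\subset \Gamma^2$ that includes all finite subsets of $\Lambda^2$. Let $x\in\Lambda$. A pair has the form $(t^n,x^n)$ with $n\ge0$ if and only if it belongs to a set $R$ of the family with the following property: whenever $(u,v)\in R$ is not $(1,1)$, also $(ut^{-1},vx^{-1})\in R$. So the set $\{t^n\mid n\geq0\}$ and the operation $(t^m,t^n)\mapsto t^{mn}$ are definable. This interprets $\N$ in $\Gamma$. Every recursively enumerable relation between the exponents is then definable in $\Gamma$.

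Choose a finite symmetric generating set of $\Gamma$ which contains one of $\Lambda$. Enumerate the strings of generators effectively, and let $\gamma_n\in\Gamma$ be the value of the $n$th string. The relations $\gamma_m=\gamma_n$ and $\gamma_l\gamma_m=\gamma_n$ are recursively enumerable, so $n\mapsto\gamma_n$ interprets $\Gamma$ in $\N$. The resulting isomorphism between $\N$ and its copy is given by the recursively enumerable relation $\gamma_n=t^m$. It remains to show that the map $t^n\mapsto\gamma_n$ is definable in $\Gamma$.

Let $I$ be the set of indices of the strings in the generators of $\Lambda$. Consider the sets $R$ of the family in which every member is a pair $(t^n,g)$ with $n\in I$ such that one of the following holds:
\begin{itemize}
\item the $n$th string is empty and $g=1$;
\item the $n$th string is the $m$th string followed by a generator $s$, and $(t^m,gs^{-1})\in R$.
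\end{itemize}
The union of these sets is $\{(t^n,\gamma_n)\mid n\in I\}$, which is therefore definable.

Now let $n$ be arbitrary. By (2) and (3), we have $g=\gamma_n$ if and only if
\[
\gamma_n\gamma_mfH=\gamma_{m'}f'H\quad\Longrightarrow\quad g\gamma_mfH=\gamma_{m'}f'H
\]
for all $m,m'\in I$ and $f,f'\in F$. The premise is recursively enumerable in $(n,m,m')$, because $H$ is finitely generated. The conclusion is definable by the previous paragraph.
\end{proof}

\section{Straight paths have large holonomy}\label{sec:holonomy}

Fix a special vertex $o$ of $X$ and put $\lambda=\lambda_1$, with the following numbering. In case (T), $o=(o_1,\dots,o_r)$ and $\lambda$ is the direction of $T_1$. In case (I), we require that deleting the first node from the diagram of $W$ leaves $A_{r-1}$, or $A_1\times A_2$ if $W$ has type $F_4$. This can be arranged in every type.

Edges are oriented. An edge from $p$ to $q$ is a \emph{$\lambda$-edge} if $\sigma(p,q)\in\R_{>0}\lambda$. The $\lambda$-edges starting at $o$ are the vertices of one type in $\Lk(o)$, and those ending at $o$ are the vertices of the opposite type.

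\begin{definition}
An edge $f'$ \emph{continues} $f$ if it starts at the vertex where $f$ ends, and the two are opposite in the link of that vertex. A \emph{straight path} is a non-empty finite sequence of $\lambda$-edges, each continuing the previous one. We write $f\preceq f'$ if there is a straight path with first edge $f$ and last edge $f'$.
\end{definition}

A straight path is a geodesic, so it is determined by its first and last edges. Fix a $\lambda$-edge $e^-$ ending at $o$ and an edge $e^+$ that continues it, and define the semigroups
\[
P=\{g\in\Gamma\mid e^+\preceq ge^-\},\qquad P_0=P\cap\Gamma_0.
\]
Every $g\in P$ is hyperbolic and has an axis through $e^-$ and $e^+$.

For a $\lambda$-edge $f$, let $Z_f$ be the spherical building of directions orthogonal to $f$. It is the residue of $f$ in the link of either endpoint. Put $Z=Z_{e^+}$. If $f'$ continues $f$, then the geodesics of length $\pi$ between $f$ and $f'$ in the link give an isomorphism $Z_f\to Z_{f'}$, the \emph{perspectivity}. Composing perspectivities gives a \emph{transport} map $\tau(f,f'):Z_f\to Z_{f'}$ whenever $f\preceq f'$. Suppose that a straight path runs along $\R\times\{y\}$ in a convex subset $\R\times Y$ of $X$. Then the space of directions of $Y$ at $y$ embeds in $Z_f$ for each edge $f$ of the path, and transport is the identity on it.

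A point of $Z_f$ has a \emph{type}, which can be read in any apartment. It is a unit vector of $\lambda^\perp$, taken up to the stabilizer of $\lambda$ in $W$. Both $\Gamma_0$ and transport preserve types. Points of $Z$ of types $v$ and $-v$ that lie in opposite chambers are antipodal.

\begin{definition}
The \emph{holonomy} of $g\in P_0$ is the automorphism
\[
\hol(g)=\tau(e^+,ge^+)^{-1}\circ g
\]
of $Z$. We put $K=\hol(P_0)$.
\end{definition}

The map $\hol$ is multiplicative. We will see in Corollary \ref{cor:extend} that $P_0$ is not empty, so $K$ is a finite group of type-preserving automorphisms of $Z$.

Join two $\lambda$-edges if one continues the other. Let $\cE$ be the connected component of $e^+$ in this graph, and let $\Lambda$ be the stabilizer of $\cE$ in $\Gamma_0$. The action of $\Lambda$ on $\cE$ has finite stabilizers and finitely many orbits.

\begin{lemma}\label{lem:connected}
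In case (I), $\cE$ contains every $\lambda$-edge that starts or ends at a vertex of the type of $o$, and $\Lambda=\Gamma_0$. In case (T), $\cE$ consists of all the edges of $T_1\times\{(o_2,\dots,o_r)\}$, and $\Lambda$ is the stabilizer of $(o_2,\dots,o_r)$ in $\Gamma_0$.
\end{lemma}

\begin{proof}
In case (I), each chamber has exactly one oriented edge whose endpoints have the same types as those of $e^+$. For two adjacent chambers, these edges share their initial or their terminal vertex, so they lie in one component by (B1). Since $X$ is gallery connected, they all lie in $\cE$. They are the $\lambda$-edges starting at vertices of the type of $o$, and a $\lambda$-edge ending at such a vertex is continued by one of them. In case (T), apply the same argument in $T_1$.
\end{proof}

A \emph{framed edge} is a pair $(f,\varphi)$, where $f\in\cE$ and $\varphi:Z\to Z_f$ is an isomorphism. If $f'$ continues $f$, draw an arrow from $(f,\varphi)$ to $(f',\tau(f,f')\varphi)$. The next lemma lets us ignore the directions of the arrows.

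\begin{lemma}\label{lem:recurrence}
If framed edges $x$ and $y$ are joined by an undirected path of arrows, then there is a directed path from $x$ to a $\Lambda$-translate of $y$.
\end{lemma}

\begin{proof}
Give equal weights, with sum $1$, to the arrows leaving each framed edge. By (B2), the weights of the arrows entering a framed edge also have sum $1$. Write $p(u,v)$ for the weight of the arrow from $u$ to $v$.

Let $\cF$ be the set of $\Lambda$-translates of the framed edges that can be reached from $x$ by directed paths. No arrow leaves $\cF$. Summing in two ways over the finitely many $\Lambda$-orbits of arrows in $\cF$ gives
\[
\sum_{u\in\Lambda\backslash\cF}\frac1{|\Lambda_u|}
=\sum_{v\in\Lambda\backslash\cF}\frac1{|\Lambda_v|}\sum_{u\in\cF}p(u,v).
\]
Each inner sum is at most $1$, so all of them equal $1$. Thus no arrow enters $\cF$ from outside, and $y\in\cF$.
\end{proof}

Forgetting the frames, and using that $\Lambda\backslash\cE$ is finite, we obtain:

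\begin{corollary}\label{cor:extend}
There is a constant $D$ such that, for all $f,f'\in\cE$, some straight path of length at most $D$ leads from $f$ to a $\Lambda$-translate of $f'$. Hence every straight path in $\cE$ can be extended, by at most $D$ at each end, to a segment $h[o,yo]$ with $h\in\Lambda$ and $y\in P_0$.
\end{corollary}

\begin{proposition}\label{prop:K}
The group $K$ is transitive on ordered pairs of opposite chambers of $Z$, and it contains an element with no fixed point in $Z$.
\end{proposition}

\begin{proof}
Let $k$ be an automorphism of $Z$, and suppose that an undirected path joins $(e^+,\id)$ to a $\Lambda$-translate of $(e^+,k^{-1})$. Apply Lemma \ref{lem:recurrence} to the predecessor of that translate which lies over the corresponding translate of $e^-$. We get $g\in P_0$ with $\tau(e^+,ge^+)=g\circ k^{-1}$, so $k\in K$.

In case (T), each $Z_f$ is the join of the links of $o_2,\dots,o_r$, and transport is the identity. If $g\in\Lambda$ acts on this join by $k$, then $(e^+,\id)$ is joined to $(ge^+,\id)=g(e^+,k^{-1})$. So $K$ contains the group induced by $\Lambda$, which contains a product of $2$-transitive groups. By Jordan's theorem each factor has an element without fixed points, and the claim follows.

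In case (I), consider a closed sequence $e^+=v_0,v_1,\dots,v_{2n}=e^+$ of vertices of $\Lk(o)$, each opposite to the next. The composition of the corresponding perspectivities is called an even projectivity. By the first paragraph, $K$ contains the group $\Pi$ of even projectivities.

If $r=2$, then $\Lk(o)$ is a generalized $m$-gon with $m\ge3$, and $Z$ is a finite set. The group $\Pi$ is $2$-transitive on it \cite{Kna}, and Jordan's theorem applies again.

If $r\ge3$, then $\Lk(o)$ is a finite irreducible Moufang building \cite{Tit}. By \cite[Theorem A]{BSV}, $\Pi$ is the group induced on $Z$ by the stabilizer of $e^+$ in the group generated by the root groups of $\Lk(o)$. By our choice of $\lambda$, the building $Z$ is that of a finite projective space, or a join of two such buildings, and $\Pi$ contains the product of the corresponding groups $\PSL_n(q)$. This product is transitive on pairs of opposite chambers. A generator of the norm one subgroup of $\mathbb{F}_{q^n}^\times$ lies in no proper subfield containing $\mathbb{F}_q$, so it gives an element of $\SL_n(q)$ with no proper non-zero invariant subspace. Taking such an element in each factor completes the proof.
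\end{proof}

\begin{lemma}\label{lem:unique}
If $g\in P_0$ and $\hol(g)$ has no fixed point, then $g$ has only one axis.
\end{lemma}

\begin{proof}
Let $\ell$ be the axis through $e^+$. The lines parallel to $\ell$ form a convex set $\R\times Y$, with $\ell=\R\times\{y\}$. The element $g$ acts on $Y$, fixes $y$, and acts on the directions at $y$ by $\hol(g)$. A second axis would give a second fixed point in $Y$, and so a fixed direction at $y$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $h\in K$ and let $c,c'$ be chambers of $Z$. There are $m\geq1$ and $k_1,\dots,k_m\in K$ such that each $k_jc$ is opposite to $c'$, and $hk_1hk_2\cdots hk_m$ has no fixed point in $Z$.
\end{lemma}

\begin{proof}
Put $d=hc'$. The possible values of $hk_j$ form the set
\[
O=\{k\in K\mid kc\text{ is opposite to }d\}.
\]
Since $K$ is finite, Proposition \ref{prop:K} shows that it suffices to prove $\langle O\rangle=K$.

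The set $O$ is non-empty, and $K_dOK_c=O$, where $K_d$ and $K_c$ are the stabilizers. So $\langle O\rangle$ contains $K_d$ and $K_{d'}$, where $d'=kc$ for some $k\in O$. As $K$ is strongly transitive, a subgroup containing $K_d$ is the stabilizer of a face of $d$ \cite[Chapter 6]{AB}. The group $K_{d'}$ is transitive on the chambers opposite to $d'$, so this face lies in all of them. By thickness it is the empty face.
\end{proof}

\section{Straight elements are definable}\label{sec:definable}

We begin with a lemma on broken paths. Let $p,q$ be special vertices. Call $[p,q]$ a \emph{forward} segment if the coefficient of $\lambda$ in $\sigma(p,q)$, with respect to the basis $\lambda_1,\dots,\lambda_r$, is positive. In that case the smallest simplex of $\Lk(p)$ containing the direction of $q$ has exactly one vertex that is a $\lambda$-edge starting at $p$. We call it the \emph{initial edge} of the segment. In the same way there is a \emph{terminal edge}, which is a $\lambda$-edge ending at $q$. In an apartment in which $q\in p+\fC$, both edges point in the direction $\lambda$.

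Suppose that the forward segment is not a straight path. Then the direction from $p$ to $q$ determines a point $z\in Z_f$, where $f$ is the initial edge. Likewise the direction from $q$ to $p$ determines a point $z'\in Z_{f'}$, where $f'$ is the terminal edge. We call these the initial and terminal \emph{deviations}. Their types are $v$ and $-v$ for some $v$.

\begin{lemma}\label{lem:aligned}
Let $[p_0,p_1],\dots,[p_{n-1},p_n]$ be forward segments such that the initial edge of each continues the terminal edge of the previous one. Then they lie in a convex subset $\R\times Y$ of $X$, in which all their initial and terminal edges point in the positive $\R$-direction.
\end{lemma}

\begin{proof}
Let $[p,q]$ be a forward segment and let $[q,\xi)$ be a ray that continues its terminal edge. We claim that the ray $[p,\xi)$ begins with the initial edge. Take a sector $Q$ with tip $q$ that contains $p$. One of its extreme rays runs backwards along the terminal edge, and so forms a line with $[q,\xi)$. By (B3), $Q$ and this line lie in an apartment, where the claim is clear.

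Choose a ray $[p_n,\xi)$ that continues the last terminal edge. By the claim and downward induction, $[p_i,\xi)$ begins with the initial edge at $p_i$ for every $i<n$. Symmetrically, there is $\zeta$ such that $[p_0,\zeta)$ is opposite to the first initial edge, and $[p_i,\zeta)$ runs backwards along the terminal edge at $p_i$ for every $i>0$. So each $p_i$ lies on a line from $\zeta$ to $\xi$. The union of all such lines is a convex set of the form $\R\times Y$ \cite[II.2.14]{BH}.
\end{proof}

Let
\[
S=\{g\in\Gamma_0\mid\sigma(o,go)\in\R_{\ge0}\lambda\}.
\]
Thus $g\in\Gamma_0$ lies in $S$ if and only if $go=o$ or $[o,go]$ is a straight path.

\begin{theorem}\label{thm:S}
There is a definable set $\Sigma\subset\Gamma$ such that $\Sigma\cap\Gamma_0=S$.
\end{theorem}

\begin{proof}
Let $s\in S$ with $so\neq o$. Let $u$ be the first edge of $[o,so]$ and let $su'$ be the last one. The \emph{label} of $s$ is the triple $(u,u',\tau(u,su')^{-1}\circ s)$, whose last entry is an isomorphism $Z_{u'}\to Z_u$. There are finitely many labels. Let $S_L$ be the set of elements with label $L$. We will find a finite set $\cW$ of words in one variable with the following property:
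\begin{equation}\label{eq:separate}
\begin{gathered}
\text{for every label $L$ and every $g\in\Gamma_0\smallsetminus S$, there is $w\in\cW$}\\
\text{such that $w(S_L)\subset U$ and $w(g)\notin U$.}
\end{gathered}
\end{equation}
This suffices. Indeed, let $\Sigma_L$ be the intersection of the sets $w^{-1}(U)$ over those $w\in\cW$ with $w(S_L)\subset U$. It is definable, and $S_L\subset\Sigma_L\cap\Gamma_0\subset S$. Take $\Sigma$ to be the union of the $\Sigma_L$ and the finite stabilizer of $o$ in $\Gamma_0$.

\medskip\noindent{\bf Step 1.} \emph{The words.}
For each $\lambda$-edge $f$ ending at $o$, choose $a_f\in\Lambda$ with $e^+\preceq a_ff$. For each $\lambda$-edge $f'$ starting at $o$, choose $b_{f'}\in\Lambda$ with $f'\preceq b_{f'}e^-$. These exist by Corollary \ref{cor:extend}. For each triple $(h,c,c')$, choose $k_1,\dots,k_m$ as in Lemma \ref{lem:product}, and choose $y_j\in P_0$ with $\hol(y_j)=k_j$. Let $\cW$ consist of the words
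\[
w(x)=(a_f\,x\,b_{f'})\,y_1\,(a_f\,x\,b_{f'})\,y_2\cdots(a_f\,x\,b_{f'})\,y_m,
\]
one for each of the finitely many choices of $(f,f',h,c,c')$.

Now fix a label $L$, with edges $u$ and $u'$, and fix $g\in\Gamma_0\smallsetminus S$.

\medskip\noindent{\bf Step 2.} \emph{The choice of $f$ and $f'$.}
Let $Q$ be a sector with tip $o$ that contains $go$. By (B1), there is a $\lambda$-edge $f$ ending at $o$ which is continued both by $u$ and by the extreme ray of $Q$ of direction $\lambda$. By (B3), the straight path $[a_f^{-1}o,o]$ and $Q$ lie in an apartment. Put $g_1=a_fg$. Then
\[
\sigma(o,g_1o)=\sigma(o,a_fo)+\sigma(o,go),
\]
and $[o,g_1o]$ is a forward segment with initial edge $e^+$. It is not straight, because $g\notin S$.

Write its terminal edge as $g_1f_1$. By (B1) again, there is a $\lambda$-edge $f'$ that continues both $f_1$ and $u'$. Put $g_2=g_1b_{f'}=a_fgb_{f'}$. Then $g_1f_1\preceq g_2e^-\preceq g_2e^+$.

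\medskip\noindent{\bf Step 3.} \emph{The choice of $h$, $c$ and $c'$.}
The edge $u$ continues $f$, and $f'$ continues $u'$. Hence $a_fsb_{f'}\in P_0$ for every $s\in S_L$. The holonomy of this element depends only on $L$, $f$ and $f'$, and we call it $h$.

Let $z\in Z$ be the initial deviation of $[o,g_1o]$. Transport the terminal deviation from $g_1f_1$ to $g_2e^+$, and write the result as $g_2z'$ with $z'\in Z$. Choose chambers $c\ni z$ and $c'\ni z'$. Let $w\in\cW$ be the word attached to $(f,f',h,c,c')$. The points $z$ and $z'$ have types of the form $v$ and $-v$, and $k_jc$ is opposite to $c'$. Therefore
\begin{equation}\label{eq:antipodal}
k_j^{-1}z'\text{ is antipodal to }z\qquad(1\le j\le m).
\end{equation}

\medskip\noindent{\bf Step 4.} \emph{We have $w(S_L)\subset U$.}
For $s\in S_L$, the element $w(s)$ lies in $P_0$ and has holonomy $hk_1\cdots hk_m$, which has no fixed point. Apply Lemmas \ref{lem:unique} and \ref{lem:U}.

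\medskip\noindent{\bf Step 5.} \emph{We have $w(g)\notin U$.}
Put $\gamma=w(g)=g_2y_1\cdots g_2y_m$. Consider the broken path through
\[
o,\quad g_1o,\quad g_2y_1o,\quad g_2y_1g_1o,\quad g_2y_1g_2y_2o,\quad\dots,\quad\gamma o,
\]
followed by its $\gamma$-translate, which ends at $\gamma^2o$. Its pieces are alternately translates of $[o,g_1o]$ and straight paths. By Step 2 it satisfies the hypothesis of Lemma \ref{lem:aligned}, so it lies in a convex set $\R\times Y$. The straight pieces project to points of $Y$. The other pieces project to non-trivial segments, whose directions at their two ends are the deviations.

Consider the first junction of these segments in $Y$. Transported to the edge $g_2y_1e^+$, the terminal deviation of the first piece becomes
\[
g_2\,\tau(e^+,y_1e^+)z'=g_2y_1k_1^{-1}z'.
\]
The initial deviation of the next non-straight piece is $g_2y_1z$. By \eqref{eq:antipodal}, the angle at this junction is $\pi$. The same computation applies at every junction, so the projection of the path is a geodesic segment $J\subset Y$.

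The path therefore lies in the flat strip $\R\times J$. In this strip all the non-straight pieces have the same vector $\nu$, and the straight pieces point in the direction $\lambda$. So the vector from $o$ to $\gamma o$ and the vector from $\gamma o$ to $\gamma^2o$ both equal $m\nu+t\lambda$, for one number $t>0$. It follows that $\gamma$ is hyperbolic and has an axis through $o$.

The direction of $\gamma o$ at $o$ lies strictly between the vertex $e^+$ and the direction of $g_1o$. These are distinct points of one simplex of $\Lk(o)$, so the direction of $\gamma o$ is not a vertex. Since $o$ is special, $\sigma(o,\gamma o)$ is not on an extreme ray of $\fC$. By Lemma \ref{lem:U}, $\gamma\notin U$. This proves \eqref{eq:separate}.
\end{proof}

To pass from $S$ to $P$ we must recognize the first and last edges of a straight path. The two cases use irreducibility in different ways.

\begin{proposition}\label{prop:PI}
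In case (I), $P$ is definable.
\end{proposition}

\begin{proof}
Call an edge that is continued by $e^+$ a predecessor. We first show that, for every $\lambda$-edge $u\ne e^+$ starting at $o$, some predecessor $f$ is neither equal nor opposite to $u$ as a vertex of $\Lk(o)$. Take an apartment of $\Lk(o)$ through $u$ and $e^+$. The vertex opposite to $e^+$ in it has this property, unless it is $u$ itself. In that case choose opposite chambers $c\ni u$ and $d\ni e^+$. By thickness, the panel of $c$ that omits $u$ lies in a second chamber opposite to $d$. Let $f$ be the new vertex of this chamber. It is opposite to $e^+$, and it is the mirror image of $u$ in the wall of the panel. It is not opposite to $u$, since $W$ is irreducible of rank at least two.

Let $\epsilon>0$ be the least non-zero sine of an angle between two vectors of $W\lambda$. Choose $n$ such that every straight path with $n$ edges is longer than $D/\epsilon$. For each straight path $\pi$ with $n$ edges that ends with a predecessor, Corollary \ref{cor:extend} gives $x_\pi\in\Gamma_0$ such that $[x_\pi^{-1}o,o]$ is a straight path extending $\pi$ backwards by at most $D$. There are finitely many such $\pi$.

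Let $g\in S$ with $go\neq o$, and let $u$ be the first edge of $[o,go]$. If $u=e^+$, then $x_\pi g\in S$ for every $\pi$. If $u\ne e^+$, take $f$ as above and an apartment containing $f$ and $go$. Extend $f$ backwards in this apartment to a straight path $\pi=[p,o]$ with $n$ edges. The vector $go-p$ is at distance more than $D$ from the line spanned by $go-o$. If $d(o,go)$ exceeds a constant, it is also at distance more than $D$ from the other rays through the points of $W\lambda$. Then $\sigma(p,go)$ is at distance more than $D$ from $\R_{\ge0}\lambda$. Since $\sigma$ is $1$-Lipschitz, $x_\pi g\notin S$.

Thus, with finitely many exceptions, an element $g\in S$ has first edge $e^+$ if and only if $x_\pi g\in\Sigma$ for all $\pi$. The symmetric argument, with multiplication on the right, tests whether the last edge is $ge^-$. Finite sets are definable, so there is a definable set $\Sigma'$ with $\Sigma'\cap\Gamma_0=P_0$.

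It remains to deal with the elements outside $\Gamma_0$. Let $l=[\Gamma:\Gamma_0]$, and let $F\subset P_0$ be a finite set with $\hol(F)=K$. We claim that
\[
g\in P\iff g^l\in P_0\ \text{ and }\ g^{l-1}yg\in P_0\text{ for all }y\in F.
\]
The elements tested on the right always lie in $\Gamma_0$, so $P_0$ may be replaced there by $\Sigma'$, and the claim implies the proposition.

The implication from left to right is clear. For the converse, choose $y\in F$ such that the holonomy of $\gamma=g^ly$ has no fixed point. Then $\gamma$ has only one axis, and it passes through $e^-$ and $e^+$. Since $g^{-1}\gamma g\in P_0$, this axis also passes through $ge^-$ and $ge^+$, with the same orientation. So $g\in P$, or $g^{-1}\in P$, or $go=o$. Only the first is compatible with $g^l\in P$.
\end{proof}

\begin{proposition}\label{prop:PT}
In case (T), both $P$ and the stabilizer $H$ of $o_1$ in $\Gamma$ are definable.
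\end{proposition}

\begin{proof}
Let $\Delta_i$ be the subgroup of $\Gamma$ that fixes $o_j$ for all $j\ne i$, and put $\Lambda_i=\Delta_i\cap\Gamma_0$. The group $\Lambda_i$ acts properly and cocompactly on $T_i$, so it is finitely generated. Theorem \ref{thm:S}, applied in the direction of $T_i$, gives a definable set $\Sigma_i$ with $\Sigma_i\cap\Gamma_0=\Lambda_i$. For $j\neq i$, the only vertex of $T_j$ fixed by $\Lambda_i$ is $o_j$. So $g\in\Delta_i$ if and only if $g^{-1}sg\in\Sigma_i$ for every $s$ in a finite generating set of $\Lambda_i$. Hence $\Delta_i$ is definable.

Let $h\in H$. Multiplying $h$ on the left by elements of $\Delta_2,\dots,\Delta_r$ in turn, we can bring each coordinate of $ho$ within a bounded distance of the corresponding coordinate of $o$. Thus $H=\Delta_2\cdots\Delta_rF$ for a finite set $F\subset H$, and $H$ is definable.

We may now quantify over the vertices in $V=\Gamma o_1=\Gamma/H$. The group $H$ is transitive on each sphere around $o_1$. So $d(o_1,go_1)=d(o_1,g'o_1)$ if and only if $HgH=Hg'H$, and equality of distances is a definable relation on $V$.

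Fix a path $o_1,v',v$ without backtracking. All vertices at distance two from $o_1$ lie in $V$. Let $B$ be the set of $x\in V$ for which $v$ is the only vertex at distance $2$ from $o_1$ and at distance $d(x,v)$ from $x$. This set is definable. If $[o_1,x]$ contains $v$, then $x\in B$. If $[o_1,x]$ does not contain $v'$, then $x\notin B$, by thickness. In the remaining case, and for $x\ne v'$, we have $x\in B$ exactly when $v'$ has degree three. So, up to one vertex, $B$ is the intersection of $V$ with a half-tree.

Since $\Gamma$ is transitive on the unoriented edges of $T_1$, taking translates and complements shows that the intersection of $V$ with every half-tree is definable. Finally, $P$ is the set of $g\in\Delta_1$ such that $go_1$ lies in the half-tree beyond $e^+$ and $g^{-1}o_1$ lies in the half-tree behind $e^-$.
\end{proof}

\section{Higher-rank building lattices are first order rigid}\label{sec:proof}

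\begin{lemma}\label{lem:faithful}
An element of $\Gamma$ that fixes every edge of $\cE$ is trivial. In case (T), $\Gamma$ acts faithfully on $T_1$.
\end{lemma}

\begin{proof}
In case (I), such an element fixes all the vertices of the type of $o$, and their convex hull is $X$.

In case (T) it suffices to prove the second claim. The kernel $N$ of the action on $T_1$ is a discrete subgroup of $\prod_{j\ne1}\Aut(T_j)$, normalized by $\prod_{j\neq1}G_j$. So each element of its projection $N_j\le\Aut(T_j)$ commutes with an open subgroup of $G_j$. An open subgroup of $G_j$ has no finite orbit in $\partial T_j$, so $N_j$ contains no hyperbolic element. Therefore $N_j$ fixes a point of $T_j$, or else fixes exactly one end. But $G_j$ normalizes $N_j$ and preserves no end and no proper subtree. Hence $N_j=1$ for all $j$.
\end{proof}

\begin{proposition}\label{prop:rich}
The set $P$ is rich.
\end{proposition}

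\begin{proof}
Choose a straight path $s$ in $\cE$ whose pointwise stabilizer $A\le\Gamma$ has the least possible order. We claim that $A=1$. By minimality, every straight path containing $s$ has the same stabilizer. Let $f\in\cE$. By Corollary \ref{cor:extend}, there are straight paths from translates of $s$ to $f$, and from $f$ to translates of $s$. A translate before $f$ and a translate after $f$ lie on one straight path, so they have the same stabilizer. Call it $A_f$. This group fixes $f$, and $A_f=A_{f'}$ when $f'$ continues $f$. Since $\cE$ is connected, $A$ fixes every edge of $\cE$, and $A=1$ by Lemma \ref{lem:faithful}.

After extending and translating $s$, we may assume that it runs from $e^-$ to $ae^+$ for some $a\in P_0$. Let
\[
M=\{g\in\Gamma\mid\text{some straight path begins with $s$ and ends with $gs$}\},
\]
where $s$ and $gs$ may overlap. This is a monoid. It contains $aP$, and every $g\in M$ with $d(o,go)>d(o,ao)$ lies in $aP$. So $M$ differs from $aP$ by a finite set, and it is definable by Propositions \ref{prop:PI} and \ref{prop:PT}.

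Let $g\in M$. Since $A=1$, the left factors of $g$ in $M$ correspond bijectively to the translates of $s$ that occur in the straight path from $s$ to $gs$. There are finitely many of them, and each is a left factor of all the later ones. So $g$ has a unique factorization into irreducible elements, and $M$ is free. By thickness, $s$ has two different continuations. Extending them to translates of $s$ gives two elements of $M$, neither of which is a left factor of the other. So $M$ has at least two letters.

By Lemma \ref{lem:Quine}, $M$ is rich. By Lemma \ref{lem:words}, so is $P\subset a^{-1}M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:biint}]
Put $P'=P\cup P^{-1}\cup\{1\}$.

Consider case (I). Since $W$ is irreducible, $W\lambda$ spans $\R^r$. Choose a basis $v_1,\dots,v_r$ of $\R^r$ consisting of positive multiples of vectors of $W\lambda$ that are translations in the affine Weyl group. Given $g\in\Gamma$, take an apartment containing $o$ and $go$. There are integers $n_i$ such that $go$ is within a bounded distance of $o+\sum_i n_iv_i$. The points $p_j=o+\sum_{i\le j}n_iv_i$ are vertices of the type of $o$. Each non-trivial segment $[p_{j-1},p_j]$ is, in one of its orientations, a straight path in $\cE$. By Corollary \ref{cor:extend}, there are $h_j\in\Gamma$ and $y_j\in P'$ such that $h_jo$ and $h_jy_jo$ are within a bounded distance of $p_{j-1}$ and $p_j$ respectively. All the bounds are independent of $g$. So there is a finite set $F$ with
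\[
\Gamma=(FP')^rF.
\]
By Proposition \ref{prop:rich} and Lemma \ref{lem:words}, $\Gamma$ is rich. Apply Theorem \ref{thm:criterion} to the subgroups $\Gamma$ and $1$.

In case (T), the segment $[o,go]$ is straight or trivial for every $g\in\Lambda$. As above, $\Lambda\subset FP'F$ for a finite set $F$, so $\Lambda$ is rich. Let $H$ be the stabilizer of $o_1$. The groups $\Lambda$ and $H$ are finitely generated, since they act properly and cocompactly on $T_1$ and on $T_2\times\dots\times T_r$ respectively. The group $\Lambda$ has finitely many orbits on $\Gamma/H$ and contains elements of infinite order. The group $H$ is definable by Proposition \ref{prop:PT}, and $\Gamma$ acts faithfully on $\Gamma/H$ by Lemma \ref{lem:faithful}. So Theorem \ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Phi$ is finitely presented. Take a finite presentation on a tuple $\vec a$ whose first $n$ entries list the elements of $N$. By Theorem \ref{thm:biint}, we may apply Theorem \ref{thm:Khelif} to $\Phi/N$ and the image of $\vec a$. Let $\psi$ be the resulting formula. Consider the sentence which asserts the group axioms and the existence of a tuple $\vec x$ such that:
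\begin{enumerate}
\item $\vec x$ satisfies the defining relations of $\Phi$;
\item $x_1,\dots,x_n$ are distinct and form a normal subgroup;
\item in the quotient by this subgroup, the image of $\vec x$ satisfies $\psi$.
\end{enumerate}
It holds in $\Phi$. Suppose that it holds in a finitely generated group $\Delta$, and let $N'$ be the subgroup in (2). By (1), $\vec a\mapsto\vec x$ extends to a homomorphism $\Phi\to\Delta$. By (2), it maps $N$ bijectively onto $N'$. By (3), it induces an isomorphism $\Phi/N\to\Delta/N'$. Hence it is an isomorphism.
\end{proof}

\begin{thebibliography}{KMS}

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[ALM]{ALM} N. Avni, A. Lubotzky and C. Meiri, \emph{First order rigidity of non-uniform higher rank arithmetic groups}, Invent. Math. 217 (2019), 219--240.

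\bibitem[AM]{AM} N. Avni and C. Meiri, \emph{On the model theory of higher rank arithmetic groups}, Duke Math. J. 172 (2023); arXiv:2008.01793.

\bibitem[BCL]{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019), 491--562.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BM1]{BM1} M. Burger and S. Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES 92 (2000), 113--150.

\bibitem[BM2]{BM2} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem[BSV]{BSV} S. Busch, J. Schillewaert and H. Van Maldeghem, \emph{Groups of projectivities and Levi subgroups in spherical buildings of simply laced type}, arXiv:2407.09226.

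\bibitem[KMS]{KMS} O. Kharlampovich, A. Myasnikov and M. Sohrabi, \emph{Rich groups, weak second order logic, and applications}, arXiv:2109.13133.

\bibitem[Khe]{Khe} A. Khelif, \emph{Bi-interpr\'etabilit\'e et structures QFA: \'etude de groupes r\'esolubles et des anneaux commutatifs}, C. R. Math. Acad. Sci. Paris 345 (2007), 59--61.

\bibitem[KL]{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.

\bibitem[Kna]{Kna} N. Knarr, \emph{Projectivities of generalized polygons}, Ars Combin. 25B (1988), 265--275.

\bibitem[Las]{Las} C. Lasserre, \emph{R. J. Thompson's groups $F$ and $T$ are bi-interpretable with the ring of the integers}, J. Symb. Log. 79 (2014), 693--711.

\bibitem[LW]{LW} J. L\'ecureux and S. Witzel, \emph{The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings}, arXiv:2605.06163.

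\bibitem[Nie]{Nie} A. Nies, \emph{Describing groups}, Bull. Symbolic Logic 13 (2007), 305--339.

\bibitem[OS]{OS} F. Oger and G. Sabbagh, \emph{Quasi-finitely axiomatizable nilpotent groups}, J. Group Theory 9 (2006), 95--106.

\bibitem[Par]{Par} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000), 263--302.

\bibitem[PR]{PR} G. Prasad and M. S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. 96 (1972), 296--317.

\bibitem[Qui]{Qui} W. V. Quine, \emph{Concatenation as a basis for arithmetic}, J. Symbolic Logic 11 (1946), 105--114.

\bibitem[Rua]{Rua} K. Ruane, \emph{Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata 84 (2001), 81--99.

\bibitem[ST]{ST} D. Segal and K. Tent, \emph{Defining $R$ and $G(R)$}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Sel]{Sel} Z. Sela, \emph{Diophantine geometry over groups VII: the elementary theory of a hyperbolic group}, Proc. Lond. Math. Soc. 99 (2009), 217--273.

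\bibitem[Swe]{Swe} E. Swenson, \emph{A cut point theorem for CAT(0) groups}, J. Differential Geom. 53 (1999), 327--358.

\bibitem[Tit]{Tit} J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Mathematics 386, Springer, 1974.

\bibitem[TW]{TW} T. Titz Mite and S. Witzel, \emph{Non-residually finite $\widetilde C_2$-lattices}, arXiv:2509.05054.

\end{thebibliography}

\end{document}
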